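# Spin Cobordism, Dirac Spectra and Arbitrary Ricci Flow Singularities

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which spin cobordism invariants survive a finite-time singularity of the Ricci flow on a closed manifold, in every dimension and with no assumption on the type of singularity. The Dirac operator of the incomplete limit metric is shown to be essentially self-adjoint, and the Dirac spectrum converges to its spectrum. It follows that the $\alpha$-invariant is conserved by every spin resolution which creates no volume and keeps Perelman's entropy bounded below. In dimension at most seven the whole cobordism class is conserved, and for the oriented class only the singular region and its replacement need to be spin. In particular, such singularities cannot remove the class of $K3$. The main tool is a Hardy inequality for the curvature scale.

## 1 Introduction

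The Swampland Program [Vaf05] looks for criteria that single out the effective theories admitting a completion to quantum gravity. Two of its proposals concern the geometry of a compact internal space. The *Ricci flow conjecture* [KLL20] refines the distance conjecture [OV06]. It moves the metric along
$$\partial_t g=-2\,\mathrm{Ric}$$
and attaches towers of light states to fixed points at infinite distance. The *Cobordism conjecture* [MV19] requires every non-trivial cobordism class to be gauged or removed by a defect. Flow singularities change topology, so one may ask whether they can be such defects.

Martín Velázquez, De Biasio and Lüst [MDL22] observed that the smooth flow and the surgery of a neck $S^{n-1}\times I$ preserve the cobordism class. They then studied the effect of discarding components, with $K3$ as their main example. Their argument uses the explicit topology of the neck. In dimension four and higher, however, singularities are not classified, and the class can jump: the Kähler–Ricci flow blows down $(-1)$-curves [SW13], which changes the signature.

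Here we prove a conservation law for all singularities (Theorem 4.1). If the singular region and its replacement carry matching spin structures, the closed manifold obtained by gluing one to the other has vanishing $\alpha$-invariant. For $n\le7$ it is therefore null-cobordant. The result is sharp: the spin hypothesis cannot be dropped, the full class can jump for $n=8$, and no spin cobordism invariant beyond $\alpha$ is conserved. The mechanism is that the Dirac index can be read off from the regular part of the limit (Theorem 4.2).

That large scalar curvature repels spinors is an idea of Gromov and Lawson [GL83]. Bär and Dahl [BD02] and Ammann, Dahl and Humbert [ADH09] used cutoff and compactness arguments to control the Dirac spectrum under surgeries with specially designed metrics, and Section 6 follows this pattern. Self-adjointness on other singular spaces is discussed by Lott [Lot25].

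At a general Ricci flow singularity the metric cannot be chosen, and the scalar curvature need not be large where the full curvature is. We replace pointwise positivity by a Hardy inequality (Theorem 4.3), whose proof rests on the work of Perelman [Per02] and Bamler [Bam20a, Bam20b, Bam20c]. The closest estimate known to us is the uniform $L^1$ curvature bound of Fang and Li [FL25b] for $n=4$ and of Li [Li26] for all $n$. That bound concerns the constant test function, whereas ours allows every test function. We do not use it.

## 2 Brief introduction to spin bordism

### 2.1 The $\alpha$-invariant

Let $X$ be a closed Riemannian spin $n$-manifold. We write $D$ both for the Dirac operator on complex spinors and for the real $Cl_n$-linear Dirac operator. The analysis below applies to both. The second operator is odd for a $\mathbb Z_2$-grading $\gamma$ and commutes with a right action of $Cl_n$.

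The group $KO_n$ consists of graded $Cl_n$-modules modulo those which extend to $Cl_{n+1}$. By the index theorem, $\alpha(X)=[\ker D]$ defines a homomorphism
$$\alpha:\Omega_n^{\rm Spin}\to KO_n .$$
It is an isomorphism for $n\le7$, and $\alpha=\hat A/2=-\sigma/16$ for $n=4$ [LM89, §II.7, §III.16].

Let $E_I$ be the sum of the eigenspaces of $D$ with eigenvalue in $I$. On the complement of the kernel, $\gamma D/|D|$ is an additional Clifford generator. Hence
$$[E_{[-a,a]}]=[\ker D]\qquad\text{for every }a\ge0. \tag{2.1}$$

The Lichnerowicz formula and Kato's inequality give, for every Lipschitz spinor,
$$\int_X 4\big|\nabla|\psi|\big|^2+R|\psi|^2\ \le\ 4\int_X|D\psi|^2 . \tag{2.2}$$

### 2.2 Cutting and pasting

Let $K,N,N'$ be compact oriented manifolds with $\partial N=\partial N'=\overline{\partial K}$. Attach their products with an interval to alternate sides of $\partial K\times(\text{hexagon})$. The resulting cobordism shows that
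$$[N\cup K]-[N'\cup K]=[N\cup\overline{N'}]. \tag{2.3}$$

## 3 Brief introduction to Ricci flow singularities

Throughout, $g(t)$, $t\in[0,T)$, is a Ricci flow on a closed manifold $M^n$ with $n\geq2$ and $T<\infty$. The maximum principle gives $\kappa\ge1$ with $R+\kappa\ge1$. Unless stated otherwise, constants depend only on $g(0)$ and $T$. Estimates are applied on each component of $M$.

### 3.1 The curvature scale and the heat kernel

Define
$$r(x,t)=\sup\big\{\rho\in(0,1]:\ |\mathrm{Rm}|\le\rho^{-2}\text{ on }B_t(x,\rho)\times([t-\rho^2,t]\cap[0,T))\big\}.$$
This function is $1$-Lipschitz in $x$. Let $G(x,t;y,s)$ be the heat kernel of the flow, and let $d\nu_{x,t;s}=G(x,t;\cdot,s)\,dV_s$. This is a probability measure.

Perelman's monotonicity bounds all pointed Nash entropies below by a constant $-Y$. We use the following known consequences. They remain valid, with the same constants, after parabolic blow-up.

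**(B1) Pseudolocality** [Per02, Theorem 10.3; Lu10]. There is $c_0\in(0,1)$ with the following property. If $\rho\le r(x,t)$ and $|t'-t|\le c_0^2\rho^2$, then $r(x,t')\ge c_0\rho$, and $|\mathrm{Rm}|(\cdot,t')\le(c_0\rho)^{-2}$ on $B_t(x,c_0\rho)$.

**(B2) Heat kernel bounds** [Bam20a, Proposition 3.12, Theorem 7.2; Per02, Corollary 9.5]. Let $\tau=t-s>0$. There is a point $z$ with $\int d_s(z,\cdot)^2\,d\nu_{x,t;s}\le C\tau$ and
$$G(x,t;y,s)\le C\tau^{-n/2}e^{-d_s(z,y)^2/9\tau}.$$
Moreover,
$$G(x,t;x,s)\ge(4\pi\tau)^{-n/2}\exp\Big(-\frac1{2\sqrt\tau}\int_0^\tau\sqrt u\,R(x,t-u)\,du\Big).$$

**(B3) Space-time size of the high curvature region** [Bam20c, Theorem 2.28]. Let $P^*(y,s;\beta)$ be the set of $(x,t)$ with $|t-s|\le\beta^2$ whose measure $\nu_{x,t;s-\beta^2}$ has $W_1$-distance less than $\beta$ from $\nu_{y,s;s-\beta^2}$. If $2\beta^2\le s$ and $\rho<1$, then
$$\big|\{r\le\rho\}\cap P^*(y,s;\beta)\big|\le C\rho^3\beta^{n-1}.$$
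Here $|\cdot|$ is space-time volume. The cited estimate gives every exponent below $4$, and we need only $3$.

The $W_1$-distance between two conjugate heat kernel measures does not increase backwards in time [Bam20a, Lemma 2.7]. Comparing the two bounds in (B2) at $y=x$ gives a constant $C_1$ such that
$$R(x,\cdot)\le\tau^{-1}\ \text{on }[t-\tau,t]\quad\Longrightarrow\quad\int d_{t-\tau}(x,\cdot)\,d\nu_{x,t;t-\tau}\le C_1\sqrt\tau . \tag{3.1}$$

### 3.2 The regular part

Let $\Omega\subset M$ be the open set of points having a neighbourhood on which the curvature stays bounded as $t\to T$. On $\Omega$ the metrics converge in $C^\infty_{\rm loc}$ to a metric $g_T$ of finite volume. This metric is in general incomplete, and $\Omega$ may be empty.

For small $\varepsilon>0$ put
$$t_\varepsilon=T-c_0^4\varepsilon^2,\qquad K_\varepsilon=\{r(\cdot,t_\varepsilon)\ge c_0\varepsilon\}.$$
Applying (B1) forwards in time shows that $K_\varepsilon$ is a compact subset of $\Omega$. Applying it backwards shows that
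$$r(\cdot,t)<\varepsilon\quad\text{on }M\setminus K_\varepsilon,\qquad t\ge t_\varepsilon . \tag{3.2}$$

### 3.3 Resolutions

For an open subset $V$ of a closed Riemannian manifold, set
$$\lambda_1(V)=\inf\Big\{\int4|\nabla\phi|^2+R\phi^2:\ \phi\in C_c^\infty(V),\ \|\phi\|_{2}=1\Big\},\qquad\lambda_1(\emptyset)=\infty .$$

**Definition 3.1.** Closed Riemannian $n$-manifolds $(M_j,h_j)$ *converge over* a Riemannian $n$-manifold $(W,g)$ if there are open sets $U_j$ exhausting $W$ and embeddings $\iota_j:U_j\to M_j$ with $\iota_j^*h_j\to g$ in $C^\infty_{\rm loc}$. The *gap* of the sequence is
$$\Lambda=\sup_{K\subset W\ \text{compact}}\ \liminf_{j\to\infty}\ \lambda_1\big(M_j\setminus\iota_j(K)\big).$$
A *resolution* of the flow is a sequence which converges over $(\Omega,g_T)$ with $\Lambda>0$.

The manifolds $M_j$ may be disconnected or empty, and their topology may depend on $j$. A surgery gives a resolution if it leaves uniformly positive scalar curvature outside a compact part of $\Omega$, as happens when necks are replaced by caps. The next criterion needs no curvature hypothesis.

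**Proposition 3.1.** *Suppose that $(M_j,h_j)$ converges over $(\Omega,g_T)$, that $\limsup\mathrm{Vol}(h_j)\le\mathrm{Vol}(\Omega)$, and that Perelman's entropy $\mu(h_j,1)$ is bounded below. Then $\Lambda=\infty$.*

*Proof.* If $\phi\in C_c^\infty(V)$ has unit norm, Jensen's inequality gives $-\int\phi^2\log\phi^2\le\log\mathrm{Vol}(V)$. The definition of $\mu$ then yields
$$\lambda_1(V)\ge\mu(h_j,1)-\log\mathrm{Vol}(V).$$
Finally, $\limsup_j\mathrm{Vol}(M_j\setminus\iota_j(K))\le\mathrm{Vol}(\Omega\setminus K)$, which is arbitrarily small for large $K$. ∎

It is known that $\mathrm{Vol}(\Omega)=\lim_{t\to T}\mathrm{Vol}(g(t))$ [FL25a, §9]. So the proposition covers the smooth time slices, as $t\searrow T$, of any continuation of the flow which attains $g_T$ on $\Omega$, creates no volume and has entropy bounded below.

## 4 The cobordism class and Ricci flow singularities

**Theorem 4.1.** *Let $(M_j,h_j)$ be a resolution. Let $K\subset\Omega$ be a compact $n$-dimensional submanifold with boundary, possibly empty, and put*
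$$N=M\setminus\operatorname{int}K,\qquad N_j=M_j\setminus\iota_j(\operatorname{int}K).$$
*Suppose that $N$ and $N_j$ carry spin structures which $\iota_j$ identifies over $U_j\setminus\operatorname{int}K$. Then, for all large $j$,*
$$\alpha\big(N\cup_{\partial K}\overline{N_j}\big)=0 .$$
*In particular, the following hold for all large $j$.*

1. *If $M$ and $M_j$ are spin and $\iota_j$ preserves the spin structures, then $\alpha(M_j)=\alpha(M)$. If also $n\le7$, then $[M_j]=[M]$ in $\Omega_n^{\rm Spin}$.*
2. *If $n\le7$, and the orientations of $N$ and $N_j$ extend to orientations of $M$ and $M_j$ preserved by $\iota_j$, then $[M_j]=[M]$ in $\Omega_n^{SO}$.*

We call the resolution in case 1 a *spin resolution*. For $n\le 7$, case 2 extends the invariance under neck surgery in [MDL22] from $S^{n-1}\times I$ to any spin region.

**Theorem 4.2.** *Let $M$ be spin. The Dirac operator $D_\Omega$ of $(\Omega,g_T)$ is essentially self-adjoint on compactly supported smooth spinors. Its spectrum is discrete, and $[\ker D_\Omega]=\alpha(M)$.*

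*Consider a spin resolution with gap $\Lambda$, and a compact interval $I\subset(-\sqrt\Lambda/2,\sqrt\Lambda/2)$ whose endpoints are not eigenvalues of $D_\Omega$. For large $j$, the operators $D_{M_j}$ and $D_\Omega$ have equally many eigenvalues in $I$, counted with multiplicity. Moreover, the whole Dirac spectrum of $g(t)$ converges in this sense to that of $D_\Omega$ as $t\to T$.*

Both results come from an estimate which involves no spin structure. Write
$$\mathcal E_t(\phi)=\int_M\big(4|\nabla\phi|^2+(R+\kappa)\phi^2\big)\,dV_t .$$

**Theorem 4.3.** *There is a constant $C$ such that, for all $t\in[0,T)$ and all Lipschitz functions $\phi$,*
$$\int_M\frac{\phi^2}{r(\cdot,t)^2}\,dV_t\le C\,\mathcal E_t(\phi). \tag{4.1}$$

## 5 A Hardy inequality along the flow

In this section we prove Theorem 4.3. Points where $R$ is comparable to $r^{-2}$ are controlled directly by $\mathcal E_t$. At the remaining points the flow is almost static, so high curvature lasts for a long time, and (B3) forces such points to be rare. Perelman's monotonicity then turns this rarity into an estimate for test functions.

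### 5.1 Points of small scalar curvature

**Lemma 5.1.** *There is a constant $C_0$ such that for every $L\geq1$ there is $\delta>0$ with the following property. Let $t\ge T/2$, $\rho=r(x,t)\le\delta$ and $R(x,t)\le\delta\rho^{-2}$. Then, for all $t'\in[t-L\rho^2,t]$,*
$$r(x,t')\le C_0\rho,\qquad|R(x,t')|\le(L\rho^2)^{-1}.$$

The proof is in the Appendix. It matters that $C_0$ does not depend on $L$.

**Lemma 5.2.** *There is a constant $C_2$ such that for every $\eta\in(0,1)$ there is $\delta>0$ with the following property. For $t\ge T/2$ and $\rho\le\delta$, put $s=\rho/\eta$, $t'=t-s^2$ and*
$$A=\{x:\ \rho/2<r(x,t)\le\rho,\ \ R(x,t)\le\delta\rho^{-2}\},$$
$$\Gamma=\{(x,y)\in A\times M:\ d_{t'}(x,y)\le2C_1s\}.$$
*Let $\Gamma_x$ and $\Gamma^y$ denote the slices of $\Gamma$ at fixed $x$ and at fixed $y$. Then:*

1. *$\nu_{x,t;t'}(\Gamma_x)\ge1/2$ for every $x\in A$;*
2. *$\Gamma^y$ is empty unless $r(y,t')\le C_2s$;*
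3. *$\int_{\Gamma^y}G(x,t;y,t')\,dV_t(x)\le C_2\eta^3$ for every $y$.*

*Proof.* Apply Lemma 5.1 with $L=4\eta^{-2}$. For small $\delta$, every $x\in A$ satisfies
$$r(x,\cdot)\le C_0\rho<1,\qquad|R(x,\cdot)|\le s^{-2}\qquad\text{on }[t',t]. \tag{5.1}$$
Statement 1 follows from (3.1) and Markov's inequality. Statement 2 follows from (5.1), since $r(\cdot,t')$ is $1$-Lipschitz.

For statement 3, take $x\in\Gamma^y$ and $t''\in(t',t]$. By (3.1), the $W_1$-distance between $\nu_{x,t'';t'}$ and the point mass at $y$ is at most $3C_1s$. Put $\beta=(3C_1+1)s$, and decrease $\delta$ so that $2\beta^2\le t'$. Monotonicity of the $W_1$-distance gives
$$\Gamma^y\times(t',t]\subset\{r\le C_0\rho\}\cap P^*(y,t';\beta).$$
By (5.1), the volume form at points of $A$ changes by at most a factor $e$ during $[t',t]$. Hence (B3) gives
$$e^{-1}s^2\,\mathrm{Vol}_t(\Gamma^y)\le C\rho^3s^{n-1}.$$
Thus $\mathrm{Vol}_t(\Gamma^y)\le C\eta^3s^n$, with $C$ independent of $\eta$. The bound $G\le Cs^{-n}$ from (B2) completes the proof. ∎

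### 5.2 Moving a test function backwards

Fix $t_1<T$ and a smooth function $\phi>0$, and write $\mathcal E=\mathcal E_{t_1}(\phi)$. Let $w_t$, $t\in[0,t_1]$, solve
$$-\partial_tw=\Delta w-Rw,\qquad w_{t_1}=\phi^2 .$$
The mass $m=\int w_t\,dV_t$ is constant, and Perelman's functional
$$\mathcal F(t)=\int\big(|\nabla w_t|^2/w_t+Rw_t\big)\,dV_t$$
is non-decreasing [Per02, §1]. Therefore
$$m\le\int(R+\kappa)\,w_t\,dV_t\le\mathcal F(t)+\kappa m\le\mathcal E . \tag{5.2}$$

**Lemma 5.3.** *For $0\le t'<t\le t_1$,*
$$\iint\Big(\sqrt{w_t(x)}-\sqrt{w_{t'}(y)}\Big)^2G(x,t;y,t')\,dV_t(x)\,dV_{t'}(y)\le C(t-t')\,\mathcal E .$$

*Proof.* We use the elementary inequality $(\sqrt a-\sqrt b)^2\le a\log(a/b)-a+b$, together with
$$\int G\,dV_{t'}(y)=1,\qquad\int w_t(x)\,G\,dV_t(x)=w_{t'}(y),\qquad\int G\,dV_t(x)\le e^{\kappa(t-t')}.$$
These bound the double integral by
$$\int w_t\log w_t\,dV_t-\int w_{t'}\log w_{t'}\,dV_{t'}+\big(e^{\kappa(t-t')}-1\big)m .$$
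Integration by parts gives $\frac d{dt}\int w_t\log w_t\,dV_t=\mathcal F(t)$. The claim now follows from (5.2). ∎

### 5.3 The weak inequality

Consider
$$S=\sup_{0\le t\le t_1,\ \rho>0}\ \rho^{-2}\int_{\{r(\cdot,t)\le\rho\}}w_t\,dV_t .$$
This is finite, because $r$ has a positive lower bound on $M\times[0,t_1]$. We show that $S\le C\mathcal E$, with $C$ independent of $t_1$ and $\phi$.

Fix $\eta$, and use the notation of Lemma 5.2 for $t\in[T/2,t_1]$ and $\rho\le\delta$. Statement 1 of that lemma and Lemma 5.3 give
$$\frac12\int_Aw_t\,dV_t\le\iint_\Gamma w_t(x)\,G\le2\iint_\Gamma w_{t'}(y)\,G+Cs^2\mathcal E .$$
By statements 2 and 3,
$$\iint_\Gamma w_{t'}(y)\,G\le C_2\eta^3\int_{\{r(\cdot,t')\le C_2s\}}w_{t'}\,dV_{t'}\le C_2^3\,\eta\,\rho^2S .$$
On the rest of the shell $\{\rho/2<r\le\rho\}$ we have $R>\delta\rho^{-2}$. By (5.2), that part contributes at most $\delta^{-1}\rho^2\mathcal E$.

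Summing over the shells of radii $\rho,\rho/2,\rho/4,\dots$ gives
$$\rho^{-2}\int_{\{r(\cdot,t)\le\rho\}}w_t\,dV_t\le6C_2^3\,\eta\,S+C(\eta)\,\mathcal E . \tag{5.3}$$
If $\rho>\delta$, the left side is at most $\delta^{-2}m$. If $t<T/2$, it is at most $Cm$, since $r$ is bounded below on $M\times[0,T/2]$. So (5.3) holds in all cases after enlarging $C(\eta)$.

Choosing $6C_2^3\eta\le1/2$ yields $S\le C\mathcal E$. At time $t_1$, which was arbitrary, this says
$$\int_{\{r(\cdot,t)\le\rho\}}\phi^2\,dV_t\le C\rho^2\,\mathcal E_t(\phi). \tag{5.4}$$
The inequality extends to all Lipschitz $\phi$ by smoothing and by using $\sqrt{\phi^2+\varepsilon}$.

### 5.4 The strong inequality

We finish with a truncation argument in the style of Maz'ya [Maz11]. Fix $t$ and put $u=-\log r\ge0$, so that $|\nabla u|\le1/r$. For integers $\ell\ge1$ and $k\ge0$, let
$$\chi_k=\max\big(0,\ 1-\ell^{-1}\operatorname{dist}(u,[k,k+1])\big).$$
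Applying (5.4) to $\chi_k\phi$ with $\rho=e^{-k}$ gives
$$\int_{\{k\le u<k+1\}}\frac{\phi^2}{r^2}\le C\int_{\{\chi_k>0\}}\Big(8|\nabla\phi|^2+(R+\kappa)\phi^2+\frac{8\phi^2}{\ell^2r^2}\Big).$$
Each point lies in at most $2\ell+1$ of the sets $\{\chi_k>0\}$. Hence the finite quantity $H=\int\phi^2/r^2$ satisfies
$$H\le C(2\ell+1)\big(2\mathcal E_t(\phi)+8\ell^{-2}H\big).$$
For large $\ell$ the last term can be absorbed. This proves Theorem 4.3. ∎

By (3.2) and (4.1), for $t\ge t_\varepsilon$ we have
$$\lambda_1\big(M\setminus K_\varepsilon,\,g(t)\big)\ge C^{-1}\varepsilon^{-2}-\kappa .$$
So for any $t_j\nearrow T$, *the slices $(M,g(t_j))$ form a resolution with $\Lambda=\infty$*.

## 6 The Dirac operator at the singular time

In this section all embeddings $\iota_j$ preserve spin structures. We identify the spinors of $g$ and of $\iota_j^*h_j$ as in [BG92], including the square root of the volume density. This identification is unitary on $L^2$ and respects the grading and the $Cl_n$-action. Under it, the coefficients of the Dirac operators converge in $C^\infty_{\rm loc}$.

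**Definition 6.1.** A Riemannian spin manifold $W$ is a *Hardy limit* if there are closed spin manifolds $X_i$ converging over $W$, continuous functions $r_i:X_i\to(0,1]$ and a constant $C$ such that:

1. for all Lipschitz $\phi$ on $X_i$,
$$\int r_i^{-2}\phi^2\le C\int\big(4|\nabla\phi|^2+R\phi^2+C\phi^2\big);$$
2. $r_i\circ\iota_i$ converges locally uniformly to a positive function $\hat r$, with $|\nabla\hat r|\le C$ and with $\{\hat r\ge\varepsilon\}$ compact for every $\varepsilon>0$.

If $M$ is spin, then $\Omega$ is a Hardy limit. Take $X_i=(M,g(t_i))$ and $r_i=r(\cdot,t_i)$ with $t_i\nearrow T$. Condition 1 is Theorem 4.3. A subsequence of the $r_i$ converges on $\Omega$ by Arzelà–Ascoli. The limit is positive by the definition of $\Omega$, and its superlevel sets are compact by (3.2).

On a Hardy limit we use the compactly supported cutoffs
$$\chi_\varepsilon=\min\big(1,\max(0,\hat r/\varepsilon-1)\big).$$
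They satisfy $|\nabla\chi_\varepsilon|\le C\,\hat r^{-1}\mathbf 1_{\{\hat r\le2\varepsilon\}}$. Consequently,
$$\psi/\hat r\in L^2\quad\Longrightarrow\quad\big\||\nabla\chi_\varepsilon|\,\psi\big\|\to0\ \text{ as }\varepsilon\to0. \tag{6.1}$$

### 6.1 Self-adjointness

**Proposition 6.1.** *On a Hardy limit, $D$ is essentially self-adjoint and its closure has compact resolvent. Every $\psi\in L^2$ with $D\psi\in L^2$ satisfies $\psi/\hat r\in L^2$.*

*Proof.* We complexify if necessary. Let $f$ be a compactly supported smooth spinor on $W$, and solve
$$(D_{X_i}\pm\sqrt{-1})\,\psi_i=f\qquad\text{on }X_i .$$
Then $\|\psi_i\|^2+\|D_{X_i}\psi_i\|^2=\|f\|^2$. Condition 1, applied to $|\psi_i|$, and (2.2) give $\|\psi_i/r_i\|\le C\|f\|$.

By elliptic regularity, a subsequence converges in $C^\infty_{\rm loc}(W)$ to a solution of $(D\pm\sqrt{-1})\psi=f$. Fatou's lemma gives
$$\|\psi/\hat r\|\le C\|f\| . \tag{6.2}$$
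By (6.1), $\chi_\varepsilon\psi\to\psi$ in the graph norm. So $\psi$ lies in the domain of the closure $\bar D$. Both operators $\bar D\pm\sqrt{-1}$ therefore have dense range, and $\bar D$ is self-adjoint.

In particular, the domain of $\bar D$ consists of all $\psi\in L^2$ with $D\psi\in L^2$. By density, (6.2) holds for $\psi=(\bar D\pm\sqrt{-1})^{-1}f$ with any $f\in L^2$. It bounds the norm of $\psi$ on $\{\hat r<\varepsilon\}$ by $C\varepsilon\|f\|$. Together with Rellich's theorem on $\{\hat r\ge\varepsilon\}$, this shows that the resolvent is compact. ∎

### 6.2 Convergence of the spectrum

The next statement assumes no Hardy inequality for the sequence itself.

**Proposition 6.2.** *Let closed spin manifolds $X_j'$ converge over a Hardy limit $W$ with gap $\Lambda>0$. Let $I\subset(-\sqrt\Lambda/2,\sqrt\Lambda/2)$ be a compact interval whose endpoints are not eigenvalues of $D_W$. Then, for large $j$,*
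$$\dim E_I(X_j')=\dim E_I(W),\qquad\alpha(X_j')=[\ker D_W].$$

*Proof.* Write $D_j$ for the Dirac operator of $X_j'$, and put $a=\max_{\lambda\in I}|\lambda|$. Choose $\Lambda'\in(4a^2,\Lambda)$ and a compact set $K\subset W$ with $\lambda_1(X_j'\setminus\iota_j(K))\ge\Lambda'$ for large $j$.

*Eigenspinors do not escape.* Let $\psi_j$ be unit eigenspinors of $D_j$ with eigenvalues in $I$. A subsequence converges in $C^\infty_{\rm loc}(W)$ to a solution $\psi\in L^2$ of $D\psi=\lambda\psi$, with $\lambda\in I$. Proposition 6.1 gives $\psi\in E_I(W)$ and $\psi/\hat r\in L^2$.

For small $\varepsilon$ we have $\chi_\varepsilon=1$ near $K$. Extend $\chi_\varepsilon$ by zero to $X_j'$. Then (2.2) gives
$$\tfrac12\sqrt{\Lambda'}\,\|(1-\chi_\varepsilon)\psi_j\|\le\big\|D_j\big((1-\chi_\varepsilon)\psi_j\big)\big\|\le a\|(1-\chi_\varepsilon)\psi_j\|+\big\||\nabla\chi_\varepsilon|\,\psi_j\big\|.$$
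It follows that
$$\limsup_j\|(1-\chi_\varepsilon)\psi_j\|\le\frac{\big\||\nabla\chi_\varepsilon|\,\psi\big\|}{\frac12\sqrt{\Lambda'}-a}.$$
The right side tends to zero with $\varepsilon$, by (6.1). Thus no mass is lost, and orthonormal families of eigenspinors subconverge to orthonormal families. Hence $\dim E_I(X_j')\le\dim E_I(W)$ for large $j$.

*Every limiting eigenspinor is attained.* Let $\Pi_j$ be the projection onto $E_I(X_j')$. If $\psi\in E_I(W)$ has eigenvalue $\lambda$, then
$$\operatorname{dist}(\lambda,\partial I)\,\|(1-\Pi_j)\chi_\varepsilon\psi\|\le\|(D_j-\lambda)\chi_\varepsilon\psi\|\ \xrightarrow{\,j\to\infty\,}\ \big\||\nabla\chi_\varepsilon|\,\psi\big\| .$$
Since $E_I(W)$ is finite-dimensional, the map $\psi\mapsto\Pi_j(\chi_\varepsilon\psi)$ is injective on it for small $\varepsilon$ and large $j$. By the first step, this map is an isomorphism onto $E_I(X_j')$.

*The index.* Take $I=[-a,a]$, with $a>0$ so small that $E_I(W)=\ker D_W$. Then $\Pi_j$ is a spectral projection of $D_j^2$, so the isomorphism above is even and $Cl_n$-linear. By (2.1),
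$$\alpha(X_j')=[E_I(X_j')]=[\ker D_W].\qquad∎$$

Theorem 4.2 follows by applying Propositions 6.1 and 6.2 to $W=\Omega$, both for the given resolution and for the slices $(M,g(t_j))$.

### 6.3 Proof of Theorem 4.1

Since $M$ need not be spin, we first replace $K$ by a spin piece. Let $P$ be a copy of $\overline N$, and form the spin manifolds
$$X=N\cup_{\partial K}P,\qquad X_j'=N_j\cup_{\partial K}P,\qquad W=(\Omega\setminus\operatorname{int}K)\cup_{\partial K}P .$$
Let $P'\subset W$ be the union of $P$ with a closed collar of $\partial K$. Fix a metric $h$ on $P'$. Fix also a smooth function $\zeta$ with values in $[0,1]$, which vanishes near $P$ and equals $1$ near the closure of the complement of $P'$.

Replace each of the metrics $g=g(t_i),\,h_j,\,g_T$ by $\zeta g+(1-\zeta)h$, and write $X_i$ for $X$ with its $i$-th metric. Both $X_i$ and $X_j'$ converge over $W$. Their gaps are $\infty$ and $\Lambda$, because nothing has changed outside a compact set.

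We check that $W$ is a Hardy limit, with $r_i=\zeta\,r(\cdot,t_i)+1-\zeta$. Condition 2 holds along a subsequence, as it does for $\Omega$. For condition 1, choose a cutoff $\zeta'$ supported in $\{\zeta=1\}$ and equal to $1$ outside $P'$. The $r_i$ are uniformly bounded below on $P'$, so
$$\int r_i^{-2}\phi^2\le C\int\phi^2+\int_Mr(\cdot,t_i)^{-2}(\zeta'\phi)^2\le C\int\phi^2+C\,\mathcal E_{t_i}(\zeta'\phi).$$
The gradient of $\zeta'$ is bounded, and the scalar curvatures of the $X_i$ are uniformly bounded below. This gives condition 1.

Proposition 6.2, applied to both sequences, yields
$$\alpha(X_j')=[\ker D_W]=\alpha(X)$$
for large $j$. The double $X$ bounds, so $\alpha(X)=0$. Since $X_j'$ is $N\cup\overline{N_j}$ with the opposite orientation, the main assertion follows.

Statement 1 is the case $K=\emptyset$, combined with the injectivity of $\alpha$ for $n\le7$. For statement 2, the same injectivity shows that $N\cup\overline{N_j}$ bounds, and (2.3) applies. ∎

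## 7 The main case study: dimension four

### 7.1 The case for $K3$

The group $\Omega_4^{\rm Spin}\cong\mathbb Z$ is generated by $K3$, which has signature $-16$. Theorems 4.1 and 4.2 give the following.

**Corollary 7.1.** *Start the Ricci flow from any metric on a closed spin four-manifold $M$. After any finite number of singularities, each followed by a spin resolution with $j$ large, the manifold still has signature $\sigma(M)$. At each singular time, the regular part carries at least $|\sigma(M)|/8$ linearly independent $L^2$ harmonic spinors. In particular, if $\sigma(M)\neq0$, the manifold never disappears.*

A flow singularity can therefore act as the defect for $[K3]$ only if its resolution breaks the spin structure or has $\Lambda\le0$. By Proposition 3.1, the second option requires creating volume or sending the entropy to $-\infty$.

The condition $\Lambda>0$ cannot be weakened to $\Lambda\ge0$. Add to $(M,g(t_j))$ a Ricci-flat $K3$ component scaled by $1/j$. The new sequence converges over $\Omega$ and has gap $0$, but its signature is $\sigma(M)-16$.

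### 7.2 The case for $\mathbb{CP}^2$

The spin hypothesis is also necessary. Consider the background $K3\sqcup16\,\mathbb{CP}^2$ of [MDL22], with a Ricci-flat metric on $K3$ and equal Fubini–Study metrics on the other components. Here $\Omega=K3$, and the constant sequence $M_j=K3$ is a resolution. The class in $\Omega_4^{SO}\cong\mathbb Z$ jumps from $0$ to $-16$.

Jumps also occur for connected flows. In a suitable Kähler class, the flow on $K3\#16\,\overline{\mathbb{CP}}{}^2$ contracts sixteen $(-1)$-curves and continues on $K3$ [SW13].

Theorem 4.1 shows that these examples reflect a general rule. Whenever a resolution changes the signature, the singular region and its replacement fail to carry matching spin structures. By contrast, a neighbourhood of an ADE configuration of $(-2)$-spheres is spin. A singularity confined to such a neighbourhood, and resolved with a matching spin structure, leaves the oriented class unchanged.

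## 8 Distances along the flow

Let $V(t)$ be the volume. Up to a constant factor, the distance used in [KLL20, MDL22] is
$$\Delta(t)=\int_0^t\Big(\frac1V\int_M|\mathrm{Ric}|^2\,dV\Big)^{1/2}dt'\ \ge\ \frac1{\sqrt n}\Big|\log\frac{V(t)}{V(0)}\Big|,$$
where the inequality follows from $V'=-\int R$ and $R^2\le n|\mathrm{Ric}|^2$.

Suppose that $\Omega=\emptyset$. Then (B1) gives $r\le c_0^{-1}\sqrt{T-t}$ everywhere. Taking $\phi=1$ in (4.1) yields
$$-(\log V)'\ge\frac{c}{T-t}-\kappa .$$
This recovers the known fact that $V\to0$ [FL25a, Li26], and it places the singularity at infinite distance. If $M$ is spin, Theorem 4.2 shows that this case requires $\alpha(M)=0$, and that all Dirac eigenvalues diverge.

If $\Omega\ne\emptyset$ and $M$ is spin, the Dirac eigenvalues converge to a discrete spectrum. In neither case does an infinite tower of Kaluza–Klein fermions become light in units of $g$. We do not decide here whether $\Delta(T)$ is always finite when $\Omega\neq\emptyset$.

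## 9 Other scenarios of interest

For $n\ge8$ the map $\alpha$ can have a kernel, and the conservation law cannot be improved.

**Proposition 9.1.** *Let $M$ be spin. The classes $[M]-[M_j]$ which occur for arbitrarily large $j$ in spin resolutions are exactly the elements of $\ker\alpha$. Moreover, a linear combination of Pontryagin numbers which vanishes on all closed spin manifolds carrying a flow with $\Omega=\emptyset$ is a multiple of $\hat A$.*

*Proof.* One inclusion is Theorem 4.1. For the other, Stolz's theorem [Sto92] represents each non-zero element of $\ker\alpha$ by a manifold $(B,h)$ of positive scalar curvature. The sequence $(M,g(t_j))\sqcup(\overline B,h/j)$ is a spin resolution with $\Lambda=\infty$, and it realises that element.

For the second statement, recall that
$$\Omega_*^{\rm Spin}\otimes\mathbb Q=\mathbb Q[K3,\mathbb{HP}^2,\mathbb{HP}^3,\dots].$$
The kernel of $\hat A$ is spanned by products having a factor $\mathbb{HP}^k$ with $k\ge2$. If that factor is made small, the product flow has $\Omega=\emptyset$. ∎

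In particular, the shrinking $\mathbb{HP}^2$ shows that the full spin class is not conserved for $n=8$.

## 10 Conclusions and Outlook

We have extended the invariance of the cobordism class from neck surgery to arbitrary finite-time singularities, under a spin hypothesis that cannot be removed. The quantity conserved in all dimensions is the $\alpha$-invariant. It is the index of a self-adjoint Dirac operator on the regular part, and for $n\le7$ it determines the class. For the Cobordism conjecture, this means that classes with $\alpha\neq0$, such as $[K3]$, need defects other than spin resolutions of flow singularities.

Our results constrain continuations of the flow but do not construct them. Two further questions are whether the conservation law extends to indices with coefficients in the group $C^*$-algebra, and whether the signature jump at a non-spin singularity can be computed from the limit geometry.

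## Appendix: Persistence of the curvature scale

We prove Lemma 5.1. Statements of this kind under a global scalar curvature bound are due to Bamler and Zhang [BZ17]. Here the bound is known at a single point only, so we use Bamler's description of static limits.

**(B4) Static limits** [Bam20c, Theorems 2.4, 2.5, 15.60; Bam20b, Theorems 9.31, 9.58]. Let $(M_i,g_i(t))$, $t\in[-T_i,0]$, be closed Ricci flows with $T_i\to\infty$ and Nash entropies at least $-Y$. Let $\nu^i_t=\nu_{x_i,0;t}$. Suppose that
$$R\ge-o(1),\qquad\sup_t\int R\,d\nu^i_t\le o(1),\qquad\int_{-T_i}^0\!\int|\mathrm{Ric}|^2\,d\nu^i_t\,dt\to0 .$$
After passing to a subsequence, there are a Ricci-flat, possibly incomplete manifold $(\mathcal R,g_\infty)$ and time-preserving embeddings $\Phi_i$, from sets exhausting $\mathcal R\times(-\infty,0)$ into $M_i\times(-T_i,0)$, with the properties below. We call a sequence of space-time sets *captured* if, for large $i$, it lies in $\Phi_i(Q)$ for a fixed compact set $Q$.

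- (a) $\Phi_i^*g_i\to g_\infty$ and $\Phi_i^*\partial_t\to\partial_t$ in $C^\infty_{\rm loc}$.
- (b) For each $t<0$, the densities of $\Phi_i^*\nu^i_t$ converge in $C^\infty_{\rm loc}$ to that of a probability measure on $\mathcal R$.
- (c) If $(y_i,t_i)$ is captured and $r(y_i,t_i)\ge\rho$, then $B_{t_i}(y_i,\rho/2)\times\{t_i\}$ is captured.

In (c), the short forward curvature bound required by [Bam20b, Theorem 9.58] is supplied by (B1).

By (a), the worldlines through a captured set remain captured over any compact interval $J\subset(-\infty,0)$. Along these worldlines, $\mathrm{Ric}\to0$ and $|\mathrm{Rm}|$ varies by $o(1)$, uniformly.

*Proof of Lemma 5.1.* Fix $C_0>5/c_0$, large in terms of $n$. Suppose that the lemma fails for some $L$. Rescaling a sequence of counterexamples with $\delta\to0$, we obtain flows on $[-T_i,0]$ with
$$T_i\to\infty,\qquad r(x_i,0)=1,\qquad R\ge-o(1),\qquad R(x_i,0)\to0 .$$
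After rescaling, the upper cutoff in the definition of $r$ tends to infinity. The identity
$$\frac d{dt}\int R\,d\nu^i_t=2\int|\mathrm{Ric}|^2\,d\nu^i_t$$
shows that the hypotheses of (B4) hold.

*The worldline of $x_i$ is captured.* We have $|\mathrm{Rm}|\le1$ on $B_0(x_i,1)\times[-1,0]$. So for a fixed small $\theta>0$ we have $r(x_i,-\theta)\ge3/4$ and, by (3.1),
$$\nu^i_{-\theta}\big(B_{-\theta}(x_i,1/8)\big)\ge1/2 .$$
By (b), these balls contain a captured sequence $(y_i,-\theta)$. Since $r(y_i,-\theta)\ge1/2$, property (c) shows that $(x_i,-\theta)$ is captured.

Hence $R(x_i,t)\to0$ uniformly on compact subsets of $(-\infty,0)$. Shi's estimates bound $\partial_tR(x_i,t)$ on $[-1/2,0]$, so the convergence is uniform on $[-L,0]$. The scalar curvature conclusion of the lemma therefore holds for large $i$.

*The curvature scale stays bounded.* The other conclusion must then fail, so there are $t_i\in[-L,0]$ with $r(x_i,t_i)>C_0$. Since $C_0$ is large, distances near $x_i$ change little during $[t_i-1,t_i]$. Thus $r(x_i,t_i-1)\ge C_0/2$, and at time $t_i-1$ we have
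$$|\mathrm{Rm}|\le C_0^{-2}\quad\text{on}\quad B_i=B_{t_i-1}(x_i,C_0/4).$$
The points $(x_i,t_i-1)$ are captured, so by (c) the balls $B_i$ are captured as well.

Take $J=[-L-1-C_0^2,\,-1/2]$. On $B_i\times J$ the Ricci tensor tends to zero uniformly, and $|\mathrm{Rm}|\le2C_0^{-2}$ for large $i$. In particular, $B_{-1/2}(x_i,C_0/5)\subset B_i$, and so
$$r(x_i,-1/2)\ge C_0/5 .$$
Now (B1) gives $r(x_i,0)\ge c_0C_0/5>1$, a contradiction. ∎
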